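\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\par\medskip}
\newcommand{\Pf}{\noindent {\em Proof.} }
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\divg}{\operatorname{div}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Collapsed Limits of Ricci-Flat Metrics\\ without Manifold Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that relatively compact unit balls in Ricci-flat $6$-manifolds can collapse to a space in which no nonempty open set is a topological manifold. It follows that Einstein metrics cannot in general be smoothed on any ball of definite size, even in the Gromov--Hausdorff sense.
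\end{abstract}

\section{Introduction}

Manifolds which collapse with bounded sectional curvature have a detailed structure theory, and one would like to know how much of it survives when only the Ricci curvature is controlled. Dai, Wei and Ye \cite{DWY} showed that a closed manifold with $|\Ric|\le1$ and conjugate radius at least $r_0$ carries a uniformly equivalent metric of bounded sectional curvature. In particular every limit of such manifolds is a manifold on an open dense set. Without the conjugate radius bound smoothing fails, by the examples of Anderson \cite{A2}. In those examples, however, the obstruction is microscopic and disappears in the limit. It has been expected that a limit space, at least one of Einstein metrics, should still look like a manifold away from a small singular set; see for instance \cite[Section 4]{Bel}. We show that this is not so.

The expectation is correct if there is no collapsing. A limit of Einstein manifolds is then smooth outside a closed set of codimension four \cite{A1,CC,ChN}. In the collapsed case there are regularity theorems in dimension four under an energy bound \cite{CT}, and in all dimensions under a condition on the local fundamental group \cite{NZ}. A general Ricci limit space is rectifiable of a unique dimension \cite{CoN}, and Naber asked whether it contains an open manifold of full measure \cite[Open Problem 3.4]{N}. For a lower Ricci bound, Hupp, Naber and Wang \cite{HNW} found limits with no manifold points at all, and Zhou \cite{Z1,Z2} gave further examples. Their surgeries use the freedom to create arbitrarily large positive Ricci curvature. The Einstein equation is elliptic and its solutions are analytic, so it allows no such local modification. The regularity theory just described is local, and the weakest conclusion one could hope to draw from it is the following.

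\medskip
\noindent{\bf Question}: Let $B_1(p_i)$ be relatively compact unit balls in Einstein $n$-manifolds with bounded Einstein constants. Does their Gromov--Hausdorff limit contain a nonempty open set which is a topological manifold?
\medskip

The answer is negative, even for Ricci-flat metrics which are close to a Euclidean ball.

\begin{theo}\label{main}
For every $\delta>0$ there are compact Ricci-flat $6$-manifolds with boundary $M_i$, and points $p_i\in M_i$ with $d(p_i,\partial M_i)>1$, such that $M_i$ converges in the Gromov--Hausdorff sense to a compact metric space $Y$ with the following properties.\\
1) The Gromov--Hausdorff distance from $Y$ to the ball of radius $2$ in $\R^4$ is less than $\delta$.\\
2) For every nonempty open $O\subset Y$, the image of $H_3(O;\Z)\to H_3(Y;\Z)$ has infinite rank.\\
In particular, no nonempty open subset of $Y$ is a topological manifold, with or without boundary.
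\end{theo}

\noindent{\bf Remark}. Products with small flat tori give examples in every dimension $n\ge6$. Topologically $Y$ is a $4$-ball from which a dense family of disjoint balls has been removed, as in \cite{Z1}. The boundary of $M_i$ is used in the construction, and we do not know whether such limits also arise from closed or complete Einstein manifolds.
\medskip

Theorem~\ref{main} excludes even a very weak form of smoothing, in which one may choose the ball and change the topology and the dimension.

\begin{theo}\label{smooth}
Let $M_i$ be as in Theorem~\ref{main}. Given $\rho,r_0>0$ and $n$, there is $\eps>0$ such that the following holds for all large $i$. No ball of radius $\rho$ in $M_i$ is $\eps$-close, in the Gromov--Hausdorff sense, to a ball of radius $\rho$ in a closed $n$-manifold which has either sectional curvature $\ge-r_0^{-2}$, or $|\Ric|\le1$ and conjugate radius $\ge r_0$.
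\end{theo}

The topological dimension of the limit also differs from its metric dimension.

\begin{theo}\label{dim}
The space $Y$ can be chosen to have covering dimension $3$ and positive $4$-dimensional Hausdorff measure.
\end{theo}

We now describe the proof. A static Ricci-flat metric $h+V^2d\theta^2$ over a $4$-manifold $X$ gives rise to Ricci-flat $6$-manifolds which collapse to $X$, and the black holes of the static metric are holes in $X$. It therefore suffices to add a small black hole to a given static metric in any prescribed open set. The obstacle is that a small black hole can rest only near a critical point of $V$. Near an existing horizon there is no critical point, and a new black hole would fall in.

We hold it up with a chain. The chain consists of a very large number of tiny black holes, placed along a gradient line of $V$ which runs from the outer boundary of $X$ down to the prescribed set. The attraction between neighbours acts as a tension. This tension is weak, but it carries the weight of the chain if the masses decrease fast enough downwards, as in a tapered cable. The analytic difficulty is that the weight of a typical black hole is much smaller than the error in the forces between neighbours, so that the forces cannot be balanced one black hole at a time. We balance instead the total force on everything below a given link. This force is a surface integral, and it can be estimated with a small relative error.

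Several ingredients have a history. Schwarzschild metrics were glued into collapsed manifolds in \cite{A2}, and filling a torus along a primitive lattice vector is the Dehn filling of \cite{A4}. Periodic chains of static black holes were found by Myers \cite{M} and Korotkin--Nicolai \cite{KN}. The expression of a force as a surface integral is due to Einstein, Infeld and Hoffmann \cite{EIH}. Solving an equation modulo a cokernel and then balancing is the scheme of Kapouleas \cite{K}.

\section{The linearized Einstein equation}

\noindent{\bf Definition}. A {\em static space} is a triple $(X,h,V)$ of the following kind. The set $X$ is a closed round ball in $\R^4$ minus the interiors of finitely many disjoint smooth closed balls lying in its interior. The outer sphere is denoted by $\partial_0X$, and the other boundary spheres are called {\em horizons}. The metric $h$ and the nonconstant function $V$ are smooth on $X$. Off the horizons, $V>0$ and
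\[
g=h+V^2d\theta^2
\]
is Ricci-flat, and $(h,V)$ extends slightly beyond $\partial_0X$ with these properties. Finally, each horizon $\Sigma$ has a period $\beta_\Sigma>0$ such that $g$ extends to a smooth metric on $D^2\times\Sigma$, where the distance to $\Sigma$ and $2\pi\theta/\beta_\Sigma$ are polar coordinates on $D^2$. Different horizons may have different periods.
\medskip

A tensor is {\em invariant} if it is preserved by the translations and reflections of $\theta$. Unless otherwise stated all tensors are invariant, and their regularity at $\Sigma$ is measured on $D^2\times\Sigma$. We integrate over $X$ against $V\,dv_h$, so that integration by parts produces no terms at the horizons. Fix $\alpha=1/2$. We write $|T|_{i,\rho}(x)$ for the scaled $C^{i,\alpha}$ norm of $T$ on the ball of radius $\rho$ about $x$, in which a derivative of order $a$ is multiplied by $\rho^a$.

The equation $\Ric_g=0$ means $V\Ric_h=\nabla^2V$ and $\Delta_hV=0$. Away from the horizons we also use $\gamma=Vh$ and $u=\log V$. For any invariant metric $g=e^{-u}\gamma+e^{2u}d\theta^2$ one has
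\begin{equation}\label{red}
\Ric_g=\Ric_\gamma-\tfrac32du^2+(\Delta_\gamma u)\left(\tfrac12\gamma-e^{3u}d\theta^2\right).
\end{equation}

Put $\bar k=k-\frac12(\tr k)g$ and $Bk=-\divg\bar k$. Identify vector fields with $1$-forms, and put $\delta^*\omega=\frac12{\cal L}_\omega g$. Then $B\Ric=0$ and $B\delta^*=\frac12(\nabla^*\nabla-\Ric)$. Consequently, if $\Ric+\delta^*\omega=\Theta$ and $\omega=0$ on $\partial_0X$, then
\begin{equation}\label{bian}
\int|\nabla\omega|^2=\int\Ric(\omega,\omega)+2\int\langle\bar\Theta,\nabla\omega\rangle .
\end{equation}
At a Ricci-flat metric, $P=D\Ric+\delta^*B$ is half the Lichnerowicz Laplacian, and $D\Ric\circ\,\delta^*=0$; see \cite{Be}.

The first result says that there are no obstructions if the boundary values are left free. Arguments of this type, based on unique continuation, appear in \cite{A3}.

\begin{theo}\label{outer}
On a static space there is a bounded linear operator $R:C^\alpha\to C^{2,\alpha}$ on symmetric $2$-tensors such that $PRE=E$, and $B(RE)=0$ on $\partial_0X$. For $\rho\le1$,
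\begin{equation}\label{schauder}
|RE|_{2,\rho/2}(x)\le C\Big(\sup_{B_\rho(x)}|RE|+\rho^2|E|_{0,\rho}(x)+\|E\|_{L^1}\Big).
\end{equation}
If $E$ is supported in a fixed compact set disjoint from the horizons, then
\begin{equation}\label{green}
|RE|(x)\le C\int|x-x'|^{-2}|E(x')|\,dx' .
\end{equation}
\end{theo}

\Pf To $Bk=0$ we add the condition that $\bar k$ vanish on pairs of vectors tangent to $\partial_0X\times\R$. This is an elliptic boundary problem for $P$. Indeed, let $\bar k=c\,e^{i\xi\cdot y-|\xi|z}$ solve the frozen problem on $\{z\ge0\}$. The tangential part of $c$ vanishes, and $\divg\bar k=0$ gives first $c_{za}=0$ for tangential $a$, and then $c_{zz}=0$.

We use the following standard facts about a second order elliptic boundary problem with smooth coefficients. It is Fredholm, with smooth kernel and cokernel, and satisfies local Schauder estimates up to the boundary (\cite{ADN}, \cite[Chapter XX]{H}). In dimension four its Green's matrix is $O(|x-x'|^{-2})$ \cite{S}. These are properties of a parametrix, which is constructed locally, and from which a generalized inverse differs by a smoothing operator. They therefore hold here: near a horizon one uses a parametrix on $D^2\times\Sigma$ averaged over $O(2)$, and no kernel bound is claimed for sources there.

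It now suffices to show that $P$ maps $\{k:Bk=0\text{ on }\partial_0X\}$ onto $C^\alpha$. For then finitely many smooth tensors in this space account for the cokernel of the boundary problem, and $R$ is the generalized inverse plus a smoothing operator of finite rank.

Let $\bar\psi$ annihilate the range; it is a smooth tensor. Given a smooth $\omega$ vanishing on $\partial_0X$, solve $B\delta^*Z=\omega$ and test against $k=\delta^*Z$. Since $Pk=\delta^*\omega$, we get $B\psi=0$. Given any smooth $k$, solve $B\delta^*Z=Bk$ and test against $k-\delta^*Z$. We get $\int\langle D\Ric(k),\bar\psi\rangle=0$. The linearized Einstein tensor is formally self-adjoint. Hence $\psi$, extended by zero to a slightly larger static space $X^+$, solves $D\Ric(\psi)=0$ in the sense of distributions.

Solve $B\delta^*Z_1=B\psi$ with $Z_1\in H^1_0(X^+)$. Then $\psi'=\psi-\delta^*Z_1$ satisfies $P\psi'=0$, so it is analytic in harmonic coordinates. On the collar $X^+\setminus X$, the analytic field $-Z_1$ solves $\delta^*Z=\psi'$. This equation expresses $\nabla^2Z$ linearly in terms of $Z$ and $\nabla\psi'$. As in Nomizu's theorem on Killing fields \cite{No}, a local solution therefore continues along every path: one integrates along radial geodesics, and the equation persists by analyticity. Since $X^+$ and the sets $D^2\times\Sigma$ are simply connected, we obtain a global solution $Z_2$, equal to $-Z_1$ on the collar and hence invariant. Now $Z=Z_1+Z_2$ lies in $H^1_0(X)$, and $\delta^*Z=\psi$. Thus $\nabla^*\nabla Z=2B\psi=0$ inside $X$. So $Z=0$ and $\psi=0$. \qed

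Next we consider the five-dimensional Schwarzschild metric
\[
\sigma=(1+|x|^{-2})^2dx^2+\Big(\frac{1-|x|^{-2}}{1+|x|^{-2}}\Big)^2d\theta^2,\qquad x\in\R^4,\ |x|\ge1 .
\]
It is Ricci-flat, with a horizon at $|x|=1$. Let $C^{i,\alpha}_a$ be the space of tensors with $|T|_{i,|x|/2}\le C|x|^a$. At infinity, $\nabla^*\nabla$ and $2P$ are $O(|x|^{-2})$ perturbations of the Laplacian of $\R^4$ acting on components. For $-2<a<0$ they are therefore Fredholm from $C^{2,\alpha}_a$ to $C^{\alpha}_{a-2}$, and the range is the annihilator of the decaying kernel, whose elements are $O(|x|^{-2})$; see \cite{Ba}. For $\nabla^*\nabla$ this kernel is zero by the maximum principle. So for $c\in\R^4$ there is a unique vector field $Y_c$ with $\nabla^*\nabla Y_c=0$ and $Y_c-c=O(|x|^{-3/2})$. Put
\[
\psi_c=\delta^*Y_c=O(|x|^{-5/2}).
\]
For $c\ne0$ the field $Y_c$ does not preserve $V$, so $\psi_c\neq0$. Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

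\begin{prop}\label{inner}
The tensors $\psi_c$ are trace free and divergence free. There is a bounded linear map $E\mapsto(k,c)$ from $C^\alpha_{-3}$ to $C^{2,\alpha}_{-1}\times\R^4$ such that $P_\sigma k=E+\chi(|x|/2)\psi_c$.
\end{prop}

\Pf Let $k$ be a decaying solution of $P_\sigma k=0$, for example $\psi_c$. Then $\tr k$ and $Bk$ are harmonic and decay, so they vanish, and $D\Ric(k)=0$. It suffices to prove that $k=\psi_c$ for some $c$.

We use the cylindrical conformal change of \cite{AM}. Write a static metric as $V=\tanh t$, $h=4\cosh^2t\;\hat g$. The equations become
\[
\Delta t=0,\qquad \Ric_{\hat g}=2\coth(2t)\nabla^2t+2(|dt|^2\hat g-dt^2),
\]
and $\sigma$ corresponds to the cylinder $[0,\infty)\times S^3$, with $t=\log|x|$. Since $k=O(|x|^{-2})$, the variations of $t$ and $\hat g$ induced by $k$ are bounded on the cylinder, together with their derivatives. By Bochner's formula,
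\[
\Delta|dt|^2=2|\nabla^2t|^2+2\coth(2t)\langle\nabla|dt|^2,\nabla t\rangle .
\]
So the variation $p$ of $|dt|^2$ is a bounded solution of $\Delta p=2\coth(2t)\,\partial_tp$. It vanishes at $t=0$, where $|dt|$ is determined by the period of $\theta$. Comparison with small multiples of the solution $\cosh2t$ gives $p=0$.

We remove the variation of $t$ by a Lie derivative along a bounded multiple of $\partial_t$. We then remove the mixed terms in the variation of $\hat g$ by a field of size $O(1+t)$ tangent to the spheres. As $p=0$, what remains is a family $\ell(t)$ of symmetric tensors on $S^3$. The linearized equations are
\[
\tr\ell'=0,\qquad\divg\ell'=0,\qquad \ell''+2\coth(2t)\ell'=2D\Ric_{S^3}(\ell)-4\ell .
\]
The transverse traceless part $\tau$ of $\ell$ was not affected by the two Lie derivatives, so it is bounded. It satisfies $\tau''+2\coth(2t)\tau'=(\nabla^*\nabla+2)\tau$. Hence $f=\|\tau\|^2_{L^2(S^3)}$ satisfies $(f'\sinh2t)'\ge4f\sinh2t$. Such a function is nondecreasing, and is unbounded unless it is zero. Thus $\tau=0$. Since $\ell'=\tau'$, the tensor $\ell$ is constant and $D\Ric_{S^3}(\ell)=2\ell$. The round sphere has no infinitesimal Einstein deformations \cite[Chapter 12]{Be}, so $\ell$ is a Lie derivative.

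We have shown that $k=\delta^*Z$ with $Z=O(|x|\log|x|)$ at infinity. The field $Z$ extends across the horizon by the continuation argument in Theorem~\ref{outer}, and it is harmonic since $Bk=0$. Hence $Z=Ax+c+o(1)$ for some matrix $A$, which is skew because $k$ decays. Rotations are Killing fields of $\sigma$, so $Z-Ax-Y_c$ is harmonic and decays. It vanishes, and $k=\psi_c$. \qed

Finally, static spaces are collapsed limits.

\begin{prop}\label{real}
For every static space, $(X,h)$ is a Gromov--Hausdorff limit of compact Ricci-flat $6$-manifolds whose boundaries converge to $\partial_0X$.
\end{prop}

\Pf Let $\tilde g=g+d\tau^2$. In this proof tensors are invariant under the translations of $(\theta,\tau)$ and under $(\theta,\tau)\mapsto(-\theta,-\tau)$. For a large integer $N$ choose integers $a_\Sigma$ with $a_\Sigma/N\to\beta_\Sigma$. Choose smooth maps $A:X\to GL_2(\R)$, tending smoothly to the identity as $N\to\infty$, such that near $\Sigma$ the matrix $A$ is constant and sends $(a_\Sigma/N,1/N)$ to $(\beta_\Sigma,0)$. Let $T^A$ be obtained from a tensor $T$ by replacing $(d\theta,d\tau)$ with $A(d\theta,d\tau)$. For $g'=(\tilde g+k)^A$ consider the equations
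\begin{equation}\label{six}
\Ric(g')+\delta^*_{g'}B_{\tilde g}k=0,\qquad B_{\tilde g}k=0\ \text{ on }\partial_0X .
\end{equation}
After undoing the substitution, these do not depend on $A$ near the horizons, and they depend smoothly on $A$ elsewhere.

For $A=\mathrm{Id}$ the linearization at $k=0$ is $P_{\tilde g}$, and it has a bounded right inverse. Indeed, write $k=k_1+2\mu\,d\tau+f\,d\tau^2$, where $\mu$ is a multiple of $d\theta$. Then $P_{\tilde g}$ acts as $P$ on $k_1$ and as $\frac12\nabla^*\nabla$ on $\mu$ and $f$, while $B_{\tilde g}k=B(k_1+fg/3)$. One solves Dirichlet problems for $\mu$ and $f$, and applies Theorem~\ref{outer} to find $k_1+fg/3$. By the implicit function theorem, (\ref{six}) has solutions with $k\to0$ in $C^{2,\alpha}$. By (\ref{bian}) and the Poincar\'e inequality, $B_{\tilde g}k=0$ for large $N$. So $g'$ is Ricci-flat.

Now divide the $(\theta,\tau)$-plane by $N^{-1}\Z^2$. This lattice has the basis $(a_\Sigma/N,1/N)$, $(1/N,0)$. Near $\Sigma$, the quotient by the first vector is completed smoothly to $D^2\times\Sigma\times\R$. The second vector acts on this freely, by a rotation and a nonzero translation. We obtain a compact manifold which projects to $X$ with fibres of diameter $O(1/N)$, and the metric on the base tends to $h$. Removing a thin collar makes the metric smooth up to the boundary. \qed

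\section{Hanging a chain of black holes}

The main step is the following. We write $d$ for the length metric of $(X,h)$.

\begin{prop}\label{step}
Let $(X,h,V)$ be a static space, $O\subset X$ a nonempty open set, and $\delta>0$. There is a static space $(X',h',V')$ with $X'\subset X$ such that\\
1) every horizon of $X$ is a horizon of $X'$, and $X'$ has a new horizon in $O$;\\
2) $h'\ge e^{-2\delta}h$ and $d'\le d+\delta$ on $X'$;\\
3) $X'$ is $\delta$-dense in $(X,d)$, and $X\setminus X'$ has Lebesgue measure at most $\delta$.
\end{prop}

We first set up the construction.

\medskip
\noindent{\em The tube.} The function $V$ is harmonic and nonconstant, so $dV\ne0$ almost everywhere and the flow of $\nabla V$ preserves volume. Since $V$ increases along this flow, an orbit stays away from the horizons and is not recurrent. Hence almost every orbit reaches $\partial_0X$, and by Sard's theorem almost every orbit does so transversally. Take such an orbit starting at an interior point of $O$. A flow box around it gives coordinates $x=(z,y)\in\R\times\R^3$ on
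\[
{\cal T}=\{0\le z\le L+\rho_0,\ |y|_\infty\le\rho_0\}\subset X,
\]
extending to small negative $z$. We arrange that ${\cal T}$ meets $\partial X$ exactly in $\{z=0\}\subset\partial_0X$, that $(L,0)\in O$, and that $\nabla^\gamma u=-a\,\partial_z$ with $a>0$. After reparametrizing $z$,
\begin{equation}\label{norm}
a\,|\partial_z|^4_\gamma=2\quad\text{on }\{y=0\}.
\end{equation}

We shall choose a small $\kappa$, then a large $K$, and then a large integer $I$. Constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on the static space and the tube. The symbol $o(1)$ refers to $I\to\infty$ with $K$ fixed.

\medskip
\noindent{\em The chain.} Put $\eps=K^{-4}$ and $J=\lfloor e^{1/\eps}I\rfloor$. For $I\le j<J$ let
\[
\lambda_j=\frac\eps j\Big(\frac J{J-j}\Big)^{1/3},\qquad n_j=\frac{j(J-j)}J,\qquad R_j=\sqrt{n_j}\,\lambda_j ,
\]
and give these the same values at $J$ as at $J-1$. Our parameters are
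\[
\xi=(\nu_j,v_j)_{I\le j<J},\qquad \nu_j\in[0.3,\,1.05],\quad v_j\in[-\kappa,\kappa]^3 .
\]
They determine points $x_j=(z_j,y_j)$, $I\le j\le J$, and a number $\Lambda>0$ by
\[
x_{j+1}-x_j=\Lambda\lambda_j\nu_j^{-1/3}(1,v_j),\qquad x_I+x_{I+1}=0,\qquad z_J=L .
\]
Since
\begin{equation}\label{len}
\sum_{j\le i<l}\lambda_i=\eps\log(l/j)+O(\eps),
\end{equation}
we have $\Lambda\asymp1$. For small $\kappa$ the chain stays in $\{|y|_\infty\le\rho_0/2\}$, and $x_J$ lies in a fixed compact subset of $O$. The point $x_I$ is just outside $X$. Its attraction will hold up the chain. Define
\[
m_j=\Lambda^3\eps^3j^{-2},\qquad s_j=\sqrt{m_j/2},\qquad S_j=Ks_j,\qquad W_j=\sum_{l>j}m_l .
\]
Thus $m_j$ is a mass, $s_j$ the corresponding horizon radius, and $W_j$ the mass below the $j$-th link. Directly from the definitions,
\begin{gather}
m_j\asymp n_j\lambda_j^3=R_j^2\lambda_j,\qquad W_j=(1+o(1))\frac{m_j^2}{(\Lambda\lambda_j)^3}\asymp n_jm_j\quad(j<J),\label{mass}\\
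S_j\asymp\frac{\eps}{Kj}\le\frac{\lambda_j}K,\qquad\sum S_j\lesssim K^{-1},\qquad\sum m_j\lesssim\frac{\eps^3}I,\label{small}\\
|z_i-z_j|\gtrsim\eps\quad\text{if }i\notin[j/2,2j].\label{far}
\end{gather}

\noindent{\em The approximate solution.} On ${\cal T}$ let $r_j(x)$ be the length of $x-x_j$ in the constant metric $\gamma(x_j)$, and put $r_j=1$ outside ${\cal T}$. Let $r=\min_jr_j$, and let $S(x)=S_j$ for an index attaining the minimum. Let $X_*$ be $X$ minus the sets $\{r_j<s_j\}$, $j>I$.

Fix a cutoff $\zeta$ on $X$, supported in ${\cal T}$ and equal to $1$ near $\{|y|_\infty\le\rho_0/2,\ z\le L\}$. Let $g_{\rm out}$ be obtained from $g$ by keeping $\gamma$ and replacing $u$ with
\[
u-\zeta\sum_{j=I}^Jm_jr_j^{-2}.
\]
With $\varphi_j=s_j^2/r_j^2$, the metric
\[
\sigma_j=(1+\varphi_j)^2h(x_j)+\Big(\frac{1-\varphi_j}{1+\varphi_j}\Big)^2V(x_j)^2d\theta^2
\]
is a rescaled copy of $\sigma$. Put $\chi_j=\chi(r_j/S_j)$ for $j>I$, and define on $X_*$
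\[
g_*=\sum\chi_j\sigma_j+\Big(1-\sum\chi_j\Big)g_{\rm out},\qquad
g_\#=\sum\chi_j\sigma_j+\Big(1-\sum\chi_j\Big)g .
\]
The second metric only serves to fix the gauge. We use the weights
\[
\eta=I^{-3/4},\qquad U=\eta+\sum_{j=I}^J\frac{s_j^2}{\max(r_j,S_j)^2},\qquad w=U\max(1,S/r),
\]
and write $[T]_i(x)=|T|_{i,cr(x)}(x)$, measured with $g_*$.

\medskip
\noindent{\em The forces.} Let $z_{j+1/2}=(z_j+z_{j+1})/2$ for $j<J$, and $z_{J+1/2}=z_J+\lambda_J$. Put
\[
Q_l=\{z_{l-1/2}\le z\le z_{l+1/2},\ |y-y_l|\le R_l\},\qquad D_j=\bigcup_{l>j}Q_l .
\]
For a metric $g'$ on $X_*$ with Einstein tensor $G$, and $I\le j<J$, define the covector
\[
(\Phi_j)_b=\int_{\partial D_j}\sqrt{\det g'}\;G^a_b\,dA_a ,
\]
where $dA_a$ is the outward vector area element in the coordinates $(z,y)$.

Proposition~\ref{step} rests on three lemmas. They hold uniformly in $\xi$ when $K$, and then $I$, is large.

\begin{lem}\label{lem1}
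There is a metric $g'=g_*+k$ on $X_*$, smooth off $\partial_0X$, such that $\omega=B_{g_\#}k$ satisfies
\[
\Ric(g')+\delta^*_{g'}\omega=\Theta,\qquad\omega=0\ \text{ on }\partial_0X .
\]
Here $\Theta=\sum_{j>I}\Theta_j$, and $\Theta_j$ is the copy on $\sigma_j$ of a tensor $\chi(|x|/2)\psi_c$. Moreover
\[
[k]_2\lesssim K^{-1}w,\qquad|\Theta|\lesssim w/r^2,\qquad w\lesssim K^{-1},
\]
and the $\Phi_j$ depend continuously on $\xi$.
\end{lem}

\begin{lem}\label{lem2}
With lengths, gradients and $\sharp$ taken in $\gamma(x_j)$,
\[
-\frac{\Phi_j^\sharp}{6\pi^2}=W_j\nabla u(x_j)+2\sum_{i\le j<l}m_im_l\frac{x_l-x_i}{|x_l-x_i|^4}+O(K^{-1}W_j).
\]
\end{lem}

\begin{lem}\label{lem3}
If $\Phi_j=0$ for all $j$, then $g'$ is Ricci-flat.
\end{lem}

We postpone the proofs of the lemmas to Section 4 and first draw the conclusions.

\medskip
\noindent{\em Proof of Proposition~\ref{step}}. Fix $j$. For $i\le j<l$ put
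\[
p_{il}=\frac{m_im_l}{W_j(z_l-z_i)^3},\qquad v_{il}=\frac{y_l-y_i}{z_l-z_i}\in[-\kappa,\kappa]^3 .
\]
By Lemma~\ref{lem2} and (\ref{norm}),
\begin{equation}\label{psi}
\Psi_j:=\frac{-\Phi_j^\sharp}{6\pi^2a(x_j)W_j}=\sum_{i\le j<l}(1+O(\kappa))\,p_{il}\,(1,v_{il})-(1,0)+O(K^{-1}),
\end{equation}
where the factors $1+O(\kappa)$ are scalars. By (\ref{mass}), $p_{j,j+1}=\nu_j+o(1)$.

We estimate the sum $P_T$ of the $p_{il}$ with $l-i=T$. Number the links from the bottom, so that the $j$-th link has number $\beta=J-j$. The links between $x_i$ and $x_l$ are numbered by a set of $T$ consecutive positive integers $b$ containing $\beta$. Let $\bar b$ be their mean. For fixed $T$, Jensen's inequality gives
\[
\frac{z_l-z_i}{\Lambda\lambda_j}\ge\frac{1-o(1)}{1.05^{1/3}}\sum_b(\beta/b)^{1/3}\ge\frac{1-o(1)}{1.05^{1/3}}\,T\,(\beta/\bar b)^{1/3}.
\]
So $p_{il}\le(1.05+o(1))T^{-3}\bar b/\beta$. The sum of $\bar b$ over all such sets is $T\beta$ if $T\le\beta$, and is $\beta(T+\beta)/2\le T\beta$ otherwise. Hence
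\[
P_T\le1.05\,T^{-2}+o(1).
\]
For every $T$, the same computation bounds the contribution of the pairs with $j/2\le i$ and $l\le2j$ by $CT^{-2}$. All other pairs together contribute $O(1/I)$, by (\ref{small}) and (\ref{far}). So we may sum over $T$, and for large $I$
\begin{equation}\label{num}
\sum_{T\ge2}P_T<0.68,\qquad\sum_{T\ge5}P_T<0.24 .
\end{equation}

It follows that $\sum p_{il}>1.04$ on the face $\nu_j=1.05$ of the parameter cube, and $\sum p_{il}<0.99$ on the face $\nu_j=0.3$.

Next suppose that one component of $v_j$ equals $\kappa$. Let $\vartheta=(z_{j+1}-z_j)/(z_l-z_i)$. The same component of $v_{il}$ is at least $(2\vartheta-1)\kappa$. There are at most nine pairs with $2\le T\le4$, and for them $p_{il}=(1+o(1))\nu_j\vartheta^3$. Also $\vartheta^3(1-2\vartheta)\le27/2048$. By (\ref{num}), this component of $\sum p_{il}v_{il}$ is at least
\[
\kappa\Big(0.3\Big(1-\frac{9\cdot27}{2048}\Big)-0.24-o(1)\Big)>0.02\,\kappa .
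\]
On the opposite face it is less than $-0.02\,\kappa$.

Choose $\kappa$ small and then $K$ large, so that the errors in (\ref{psi}) do not affect these signs. Each component of the continuous map $\xi\mapsto(\Psi_j)_j$ then has opposite signs on the two corresponding faces of the cube. By the Poincar\'e--Miranda theorem this map has a zero. For this $\xi$ the metric $g'=h'+V'^2d\theta^2$ is Ricci-flat by Lemma~\ref{lem3}, and the horizon about $x_J$ lies in $O$.

By construction and Lemma~\ref{lem1}, $(1-CK^{-1})h\le h'\le Ch$ on $X_*$, and $h'\le(1+CK^{-1})h$ outside the disjoint balls $\{r_j<2S_j\}$. A curve can be diverted around all these balls at a total cost of $C\sum S_j\lesssim K^{-1}$. This gives 2) for large $K$, and 3) follows from (\ref{small}). Finally, let $X'$ be obtained from $X_*$ by decreasing the outer radius by a sufficiently small amount. Then $g'$ extends beyond $\partial_0X'$, as the definition requires. \qed

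\noindent{\em Proof of Theorem~\ref{main}}. Let $X_0$ be the closed ball of radius $2$, with the Euclidean metric and $V=3+x^1$. The metric $g$ is flat, so this is a static space. Let $O_1,O_2,\dots$ run through the rational open balls of $\R^4$, each occurring infinitely often, and choose $\delta_i>0$ with $\delta_*=\sum\delta_i$ small. If $O_i$ meets $X_{i-1}$, obtain $X_i$ from Proposition~\ref{step} applied to $O_i\cap X_{i-1}$ and $\delta_i$. Otherwise make no change. Put $Y=\bigcap X_i$.

The length metrics satisfy $e^{-\delta_i}d_{i-1}\le d_i\le d_{i-1}+\delta_i$. So they converge uniformly on $Y\times Y$ to a continuous function $d_Y$ with
\begin{equation}\label{dy}
e^{-\delta_*}|x-x'|\le d_Y(x,x')\le|x-x'|+\delta_* .
\end{equation}
Thus $d_Y$ is a metric inducing the topology which $Y$ inherits from $\R^4$. The set $Y$ is $(e^{\delta_*}\sum_{l>i}\delta_l)$-dense in $(X_i,d_i)$. Hence $(X_i,d_i)\to(Y,d_Y)$, and 1) holds. Proposition~\ref{real} and a diagonal argument give the manifolds $M_i$. For $p_i$ we take points lying over a point of $Y$ near the origin.

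All horizons of all $X_i$ are contained in $Y$. A rational ball which meets $Y$ meets every $X_i$, so it contains infinitely many horizons. These spheres bound disjoint open balls in $\R^4\setminus Y$. Their winding numbers about points of those balls show that they are linearly independent in $H_3(Y;\Z)$. This proves 2). \qed

\section{Proofs of the three lemmas}

We begin with the weights. The points $x_j$ lie on the graph of a function $y=f(z)$ with bounded Lipschitz constant, which we extend by constants beyond the ends of the chain. Thus
\begin{equation}\label{graph}
r\gtrsim|y-f(z)|\quad\text{on }{\cal T}.
\end{equation}
Suppose that $r_j(x)\asymp r(x)$. Then $r_i(x)\gtrsim r+|z_i-z_j|$ for all $i$. By (\ref{small}) and (\ref{far}), the indices $i\notin[j/2,2j]$ contribute $O(\eps/I)\le\eta$ to $U$. For the others, $s_i\asymp s_j$ and $|z_i-z_j|\gtrsim|i-j|\eps/j$. Summing, we find that the terms with $i\ne j$ contribute $O(\eps)=O(K^{-4})$ to $U$, and that
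\begin{equation}\label{U}
U\asymp K^{-2}\ \text{ for }r\le2S,\qquad U\lesssim\eta+K^{-2}S/r\ \text{ for }r\ge S .
\end{equation}
In particular $w\lesssim K^{-1}$ on $X_*$. Put
\[
q=r^{-3/2}+r^{-2}\min\big(1,(S/r)^{1/2}\big).
\]
Since $\eta S_J^{-1/2}=o(1)$, (\ref{U}) gives
\begin{equation}\label{wq}
w/r^2\lesssim K^{-1}q\quad\text{on }X_* .
\end{equation}

We claim that for all $x\in X$,
\begin{equation}\label{kato}
\int_{r\ge S/2}\frac{q(x')}{|x-x'|^2}\,dx'\lesssim1,\qquad
\int_{r\ge S/2}\frac{q(x')U(x')}{|x-x'|^2}\,dx'\lesssim U(x).
\end{equation}
By (\ref{graph}), $\int_{B_t(x)}r^{-b}\lesssim t^{4-b}$ for $0\le b<3$. Summation over dyadic $t$ handles the term $r^{-3/2}$. For the other term put $t_0=c\max(r(x),S(x))$. The integrand $q$ is $O(t_0^{-2})$ on the relevant part of $B_{t_0}(x)$, which therefore contributes $O(1)$. A dyadic shell of radius $t\ge t_0$ contributes at most $C(\sup S/t)^{1/2}$, the supremum being over the shell. By (\ref{far}) this supremum is $O(S(x))$ if $t\le c\eps$, and it is always less than $\eps$. So the contributions have bounded sum, which proves the first inequality. For the second, put $\tilde r_j=\max(r_j,S_j)$. The triangle inequality gives
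\[
\frac1{|x-x'|^2\,\tilde r_j(x')^2}\lesssim\frac1{\tilde r_j(x)^2}\Big(\frac1{|x-x'|^2}+\frac1{|x_j-x'|^2}\Big).
\]
Apply the first inequality at $x$ and at $x_j$ (its proof also applies at $x_I$), multiply by $s_j^2$, and sum over $j$.

\medskip
\noindent{\em Proof of Lemma~\ref{lem1}}. We use the norms
\[
\|k\|=\sup[k]_2/w,\qquad\|E\|'=\sup[E]_0/(qw).
\]
Write
\[
{\cal F}(k)=\Ric(g_*+k)+\delta^*_{g_*+k}B_{g_\#}k=\Ric(g_*)+{\cal P}k+{\cal Q}(k),
\]
where ${\cal P}$ is the linearization at $0$. The metrics $g_*$ and $g_\#$ are uniformly regular at the scale $r$. So by (\ref{wq}), on any fixed bounded set,
\begin{equation}\label{quad}
\|{\cal Q}(k)-{\cal Q}(k')\|'\lesssim K^{-1}\|k-k'\| .
\end{equation}

Next we show that
\begin{equation}\label{err}
\|\Ric(g_*)\|'\lesssim K^{-1}.
\end{equation}
For $r\le S$ the metric $g_*$ is Ricci-flat. On $\{S_j\le r_j\le2S_j\}$, the metrics $g_{\rm out}$ and $\sigma_j$ have the same term of first order in $\varphi_j$. Hence $[g_{\rm out}-\sigma_j]_2\lesssim K^{-4}+S_j$, and $[\Ric(g_*)]_0\lesssim K^{-4}S_j^{-2}\lesssim K^{-2}qw$. Elsewhere we use (\ref{red}). Since $\Delta_\gamma r_j^{-2}=O(r_j^{-3})$,
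\[
[\Ric(g_*)]_0\lesssim U^2/r^2+(U-\eta)/r .
\]
The first term is controlled by (\ref{wq}). The second is at most $K^{-1}Ur^{-3/2}$. This is clear if $r\le K^{-2}$, and otherwise $U-\eta\lesssim K^4/I=o(1)\eta$. So (\ref{err}) holds.

We now construct an approximate right inverse of ${\cal P}$, modulo $\Theta$. Let $\|E\|'\le1$. For $j>I$ the tensor $E_j=\chi(2r_j/S_j)E$ is supported where $g_*=\sigma_j$, and $[E_j]_0\lesssim K^{-2}S_j/r_j^3$. By Proposition~\ref{inner} and scaling, we can solve $P_{\sigma_j}k_j=E_j+\Theta_j$ with
\[
[k_j]_2\lesssim K^{-2}S_j/r_j\ \text{ on }\{r_j\le 2S_j\},\qquad|\Theta_j|\lesssim w/r^2 .
\]
Put
\[
E'=E-\sum_j\big(E_j+[P_{\sigma_j},\chi_j]k_j\big).
\]
This tensor is supported in $\{r\ge S/2\}$ and satisfies $[E']_0\lesssim qU$. Regard it as a tensor on the original space $X$, and let $k_0=RE'$. Split $E'$ with the cutoff $\zeta$. The part $(1-\zeta)E'$ is $O(\eta)$ in $C^\alpha$. To $\zeta E'$ we apply (\ref{green}) and (\ref{kato}). This gives $|k_0|\lesssim U$. Also $\|E'\|_{L^1}\lesssim\inf U$ by (\ref{kato}). So (\ref{schauder}) gives $[k_0]_2\lesssim U$ wherever all $r_j\ge2s_j$.

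Let $\chi^0=\prod_{j>I}(1-\chi(r_j/2s_j))$, and define the linear maps
\[
k(E)=\chi^0k_0+\sum\chi_jk_j,\qquad\Theta(E)=\sum\Theta_j .
\]
Then $\|k(E)\|\lesssim1$. On $\partial_0X$ we have $B_{g_\#}k(E)=Bk_0=0$. Furthermore
\[
{\cal P}k(E)-E-\Theta(E)=\sum_j({\cal P}-P_{\sigma_j})(\chi_jk_j)+\big({\cal P}(\chi^0k_0)-Pk_0\big).
\]
The $j$-th summand is supported in $\{S_j\le r_j\le2S_j\}$, where $g_*$ and $g_\#$ differ from $\sigma_j$ by $O(K^{-2})$. It is therefore $O(K^{-2}qw)$. For $r\ge S$ the last term is $O(U^2/r^2)$. For $r_j\le S_j$ it is at most
\[
C\Big(\frac{s_j^2}{r_j^2}+r_j\Big)\frac{K^{-2}}{r_j^2}\lesssim K^{-1}\,\frac{K^{-2}S_j}{r_j^3}\lesssim K^{-1}qw .
\]
All these bounds hold for $[\,\cdot\,]_0$. Thus
\[
\|{\cal P}k(E)-E-\Theta(E)\|'\lesssim K^{-1}\|E\|'.
\]

Together with (\ref{quad}) and (\ref{err}), this shows that $E\mapsto E-{\cal F}(k(E))+\Theta(E)$ is a contraction of the unit ball, whose fixed point has $\|E\|'\lesssim K^{-1}$. This is the required solution. The equation is elliptic, so $g'$ is smooth off $\partial_0X$.

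For continuity in $\xi$, identify the spaces $X_*$ for nearby parameters by a smooth family of diffeomorphisms which respect the Schwarzschild coordinates near the new horizons. Each iterate of the contraction, starting from $0$, is bounded in $C^\alpha$ and depends continuously on $\xi$ in $C^{\alpha/2}$. The iterates converge uniformly in $\xi$. So $k$ depends continuously on $\xi$ in $C^2$, and the $\Phi_j$ are continuous. \qed

For the other two lemmas we need a sharper bound on the slabs:
\begin{equation}\label{slab}
1+\frac Ur\lesssim\frac{m_l}{r^3}+\frac{R_l^2}{r^2}\quad\text{on }Q_l\cap\{r_l\ge S_l\}.
\end{equation}
On $Q_l$ we have $r\asymp r_l\lesssim R_l\lesssim n_l\lambda_l$. If $i\in[l/2,2l]$ and $|i-l|=t$, the definition of the $\lambda_j$ gives $|z_i-z_l|\gtrsim\lambda_l\,t\,(1+t/n_l)^{-1/3}$. Summing separately over $t\le n_l$ and $t>n_l$, we get
\[
U\lesssim\frac{m_l}{r^2}+\frac{m_l}{\lambda_lr}+\frac{m_l}{n_l\lambda_l^2}+\eta .
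\]
The third term is bounded by a multiple of the second, which is comparable to $R_l^2/r$. Also $R_l\gtrsim\eps J^{-2/3}\ge\eta$ for large $I$. This proves (\ref{slab}).

\medskip
\noindent{\em Proof of Lemma~\ref{lem2}}. Let $\gamma',u'$ be the variables of $g'$. By (\ref{red}),
\[
\sqrt{\det g'}\,G^a_b=\sqrt{\det\gamma'}\,\big(G(\gamma')-T(\gamma',du')\big)^a_b,\quad T(\gamma,du)=\tfrac32\big(du^2-\tfrac12|du|^2\gamma\big).
\]
Using the generalized Kronecker symbol, $G(\gamma')^a_b=-\frac14\delta^{acd}_{bef}R^{ef}{}_{cd}$. Writing the curvature in terms of the Christoffel symbols gives Freud's identity \cite{F}:
\[
\sqrt{\det\gamma'}\,G(\gamma')^a_b=-\tfrac12\partial_c\big(\sqrt{\det\gamma'}\,\delta^{acd}_{bef}\,\gamma'^{fp}\,\Gamma^e_{dp}\big)-{\bf t}^a_b(\gamma',\partial\gamma'),
\]
where ${\bf t}$ is a quadratic form in $\partial\gamma'$ with coefficients smooth in $\gamma'$. The expression being differentiated is skew in $a,c$, so the first term has no flux through a closed hypersurface. Therefore $-\Phi_j$ is the flux through $\partial D_j$ of
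\[
F=\sqrt{\det\gamma'}\,T(\gamma',du')+{\bf t}(\gamma',\partial\gamma').
\]

Put $\gamma_j=\gamma(x_j)$. We compare $F$ with
\begin{gather*}
F_j=\sqrt{\det\gamma_j}\,T(\gamma_j,du_j)+{\bf t}(\gamma_j,\partial\gamma(x_j)),\\
u_j(x)=du(x_j)\cdot x-\sum_{i=I}^J\frac{m_i}{|x-x_i|^2_{\gamma_j}} .
\end{gather*}
On $\partial D_j$ we have $g_*=g_{\rm out}$ and $w=U$, and both $F$ and $F_j$ are $O((1+U/r)^2)$.

By (\ref{len}), the slabs $Q_l$ with $j<l\le Kj$ are within $O(\eps\log K)$ of $x_j$. On the part of $\partial D_j$ in these slabs, Lemma~\ref{lem1} gives
\[
|\gamma'-\gamma_j|\lesssim K^{-1},\qquad|\partial\gamma'-\partial\gamma(x_j)|+|du'-du_j|\lesssim K^{-1}(1+U/r).
\]
Indeed, replacing $\gamma(x_i)$ by $\gamma_j$ causes a relative error $O(K^{-1})$ if $|x_i-x_j|\le K^{-1}$, and the remaining indices contribute $O(K^3/I)$ to the gradients. So on this part $|F-F_j|\lesssim K^{-1}(1+U/r)^2$.

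We next integrate $(1+U/r)^2$. On the top face of $D_j$ we have $r\gtrsim\lambda_j+|y-y_{j+1}|$. By (\ref{slab}) and (\ref{mass}) the integral over this face is at most
\[
C\int_0^\infty\frac{R_j^4\,\rho^2}{(\lambda_j+\rho)^4}\,d\rho\lesssim\frac{R_j^4}{\lambda_j}\asymp W_j .
\]
The rest of $\partial D_j$ consists of the sides of the slabs $Q_l$, the ledges between consecutive slabs, and the bottom of $Q_J$. We have $|y_{l+1}-y_l|\lesssim\lambda_l$, $|R_{l+1}-R_l|\lesssim R_l/n_l\lesssim\lambda_l$ and $R_J\asymp\lambda_J$. So the part belonging to $Q_l$ has area $O(R_l^2\lambda_l)=O(m_l)$. On it $r\asymp R_l$, so that $1+U/r\lesssim1$ by (\ref{slab}). The whole integral is therefore $O(W_j)$, and the slabs with $l>Kj$ contribute at most $C\sum_{l>Kj}m_l\lesssim W_j/K$. Hence the fluxes of $F$ and $F_j$ differ by $O(W_j/K)$.

It remains to compute the flux of $F_j$. Its second term is constant and has no flux. Its first term is divergence free away from the $x_l$, since $u_j$ is harmonic for $\gamma_j$. Near $x_l$ write $u_j=f_l-m_l|x-x_l|^{-2}_{\gamma_j}$ with $f_l$ smooth. On a shrinking sphere about $x_l$ only the cross terms contribute, and they give $\frac32\cdot4\pi^2m_l\,df_l(x_l)$. Now
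\[
\nabla f_l(x_l)=\nabla u(x_j)+2\sum_{i\ne l}m_i\frac{x_l-x_i}{|x_l-x_i|^4}.
\]
Multiply by $m_l$ and sum over $l>j$. The terms with $i>j$ cancel in pairs, and the lemma follows. \qed

\noindent{\em Proof of Lemma~\ref{lem3}}. We first show that
\begin{equation}\label{hardy}
\int_{X_*}\phi^2/r^2\lesssim\int_{X_*}|\nabla\phi|^2\quad\text{if }\phi=0\text{ on }\partial_0X .
\end{equation}
On the original space $X$ this follows from (\ref{graph}), Hardy's inequality on the three-dimensional slices $\{z=\text{const}\}$, and the Poincar\'e inequality. Given $\phi$ on $X_*$, let $\phi_j$ be its mean on $\{s_j\le r_j\le4s_j\}$. Replace $\phi$ there by $\phi_j+\chi^0(\phi-\phi_j)$, and extend it by $\phi_j$ over the hole. The Poincar\'e inequality on a fixed compact piece of $\sigma$ bounds both the energy of the new function and the change in the left side by $C\int|\nabla\phi|^2$. This proves (\ref{hardy}).

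By Lemma~\ref{lem1}, $|\Ric(g')|\lesssim K^{-1}r^{-2}$. So (\ref{bian}) and (\ref{hardy}), applied to $\phi=|\omega|$, give
\begin{equation}\label{om}
\|\nabla\omega\|_{L^2}+\|\omega/r\|_{L^2}\lesssim\|\Theta\|_{L^2}.
\end{equation}

Fix $l>I$, and let $N_l$ be the $L^2$ norm of $|\Theta|+|\nabla\omega|+|\omega|/r$ on $Q_l$. For a constant unit vector $c$, let $Y_c$ and $\psi_c$ now refer to $\sigma_l$, so that $\|\psi_c\|_{L^2}\asymp s_l$. Choose $c$ so that $\Theta_l$ is a nonnegative multiple of $\chi(r_l/2s_l)\psi_c$. Then
\begin{equation}\label{lower}
\int\langle\Theta_l,\chi_l\psi_c\rangle_{\sigma_l}\gtrsim s_l\|\Theta_l\|_{L^2}.
\end{equation}
Put $Z=\chi_lY_c+(1-\chi_l)c$. The flux of $G$ through $\partial Q_l$ is $\Phi_{l-1}-\Phi_l$, where $\Phi_J=0$, so it vanishes. By the Bianchi identity,
\begin{equation}\label{zero}
\int_{Q_l}\langle G,\tfrac12{\cal L}_Zg'\rangle_{g'}=0 .
\end{equation}

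We claim that $\frac12{\cal L}_Zg'-\chi_l\psi_c$ has norm $O(K^{-1/2}s_l)$ in $L^2(Q_l)$. For $r_l\le S_l$ this tensor is $\frac12{\cal L}_Zk=O(K^{-2}S_l/r_l^2)$, with norm $O(K^{-1}s_l\sqrt{\log K})$. For $S_l\le r_l\le2S_l$ it is $O(K^{-3/2}/S_l)$, with norm $O(K^{-1/2}s_l)$. Elsewhere it is $O(1+U/r)$, and by (\ref{slab}) its squared norm is at most
\[
C\big(m_l^2/S_l^2+R_l^4\big)\lesssim(K^{-2}+n_l\lambda_l)\,m_l\lesssim K^{-2}s_l^2,
\]
because $n_l\lambda_l\le\eps$. This proves the claim.

Now $G$ is the trace reversal of $\Theta-\delta^*_{g'}\omega$, the tensor $\psi_c$ is trace free, and $[g'-\sigma_l]_2\lesssim K^{-1}$ on the support of $\chi_l$. So (\ref{zero}) gives
\[
\int\langle\Theta_l,\chi_l\psi_c\rangle_{\sigma_l}=\int\langle\delta^*_{\sigma_l}\omega,\chi_l\psi_c\rangle_{\sigma_l}+O(K^{-1/2}s_lN_l).
\]
Since $\psi_c$ is divergence free, the integral on the right equals $-\int\psi_c(\nabla\chi_l,\omega)$. The $L^2$ norm of $\psi_c$ on $\{r_l\ge S_l\}$ is $O(K^{-1/2}s_l)$, so this integral is also $O(K^{-1/2}s_lN_l)$. By (\ref{lower}),
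\[
\|\Theta_l\|_{L^2}\lesssim K^{-1/2}N_l.
\]
The slabs have disjoint interiors. Squaring, summing over $l$ and using (\ref{om}), we obtain $\|\Theta\|_{L^2}\lesssim K^{-1/2}\|\Theta\|_{L^2}$. For large $K$ this forces $\Theta=0$. Then $\omega=0$ by (\ref{om}), and $\Ric(g')=0$. \qed

\section{Applications}

We use two known results. First, a pointed limit of complete $n$-manifolds with a uniform lower sectional curvature bound is a finite-dimensional Alexandrov space, and so has an open dense subset which is a topological manifold \cite{BGP}. Second, a closed $n$-manifold with $|\Ric|\le1$ and conjugate radius $\ge r_0$ carries a metric which is $C(n,r_0)$-bi-Lipschitz to the given one and has sectional curvature bounded by $C(n,r_0)$ \cite[Theorem 1.1]{DWY}.

\medskip
\noindent{\em Proof of Theorem~\ref{smooth}}. Suppose that there is no such $\eps$. Passing to subsequences, we find a closed $\rho$-ball in $Y$ which is isometric to a closed $\rho$-ball in a pointed limit $A$ of manifolds from one of the two classes. For the first class $A$ is an Alexandrov space. For the second, the identity maps to the smoothed metrics subconverge to a bi-Lipschitz homeomorphism from $A$ to an Alexandrov space. In both cases $A$ is a length space with an open dense subset which is a manifold, so the closed ball also has such a subset. The corresponding subset of $Y$ meets the open $\rho$-ball. This contradicts Theorem~\ref{main}. \qed

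\noindent{\em Proof of Theorem~\ref{dim}}. The space $Y$ constructed in Section 3 is homeomorphic to a compact subset of $\R^4$ with empty interior, so its covering dimension is at most $3$. It contains $3$-spheres, so the dimension equals $3$. By part 3) of Proposition~\ref{step}, this subset has positive Lebesgue measure. By (\ref{dy}) the inclusion $(Y,d_Y)\to\R^4$ is Lipschitz. Hence $Y$ has positive $4$-dimensional Hausdorff measure. \qed

\end{document}
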